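# Blow-up at small viscosity of all spherically symmetric isothermal Navier–Stokes flows with a central vacuum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the 3-D isothermal compressible Navier–Stokes equations in a ball, with constant viscosities. We prove that every regular spherically symmetric datum whose density vanishes near the centre leads to blow-up once the viscosity is small. No sign or largeness condition is imposed on the velocity, and the gas may start at rest. The lifespan tends to zero with the viscosity, the vacuum shrinks to a point, and the density and the velocity become unbounded. For each fixed viscosity, blow-up occurs on an open set of spherically symmetric classical data with a central vacuum.

## 1. Introduction

Let $\Omega=B_R\subset\mathbb R^3$. The density $\rho$ and the velocity $u$ of a viscous barotropic gas in $\Omega$ satisfy

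$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad
\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)-\mathcal Lu+\nabla P(\rho)=0,\qquad u|_{\partial\Omega}=0. \tag{1.1}
$$

Here $\mathcal Lu=\mu\Delta u+(\mu+\lambda)\nabla\operatorname{div}u$ and $P=A\rho^\gamma$, with $A>0$ and $\gamma\ge1$. The constant viscosities satisfy $\mu>0$ and $2\mu+3\lambda\ge0$. We write $\nu=2\mu+\lambda$.

Global weak solutions were constructed by Lions [17] and by Feireisl, Novotný and Petzeltová [7] for $\gamma$ in a suitable range. Hoff [9] constructed spherically symmetric ones for $\gamma=1$. Smooth solutions are global near equilibrium [18]. They are also global for small energy, even with vacuum [12].

For large data we use the local theory of Cho, Choe and Kim [5], which holds for any $P\in C^1[0,\infty)$. Suppose that

$$
0\le\rho_0\in W^{1,6},\qquad u_0\in H^1_0\cap H^2, \tag{1.2}
$$

and that $-\mathcal Lu_0+\nabla P(\rho_0)=\rho_0^{1/2}g$ for some $g\in L^2$. Then there is a unique strong solution on a maximal interval $[0,T^*)$. For every $T<T^*$,

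$$
\rho\in C([0,T];W^{1,6}),\quad u\in C([0,T];H^1_0\cap H^2)\cap L^2(0,T;W^{2,6}),\quad u_t\in L^2(0,T;H^1). \tag{1.3}
$$

If $T^*<\infty$, then

$$
\limsup_{t\to T^*}\big(\|\rho\|_{W^{1,6}}+\|\nabla u\|_{L^2}\big)=\infty. \tag{1.4}
$$

For $H^3$ data satisfying a stronger compatibility condition, the solution is classical for a short time [6].

Huang and Xin [13] showed that, for $\gamma>1$ and $\lambda<7\mu$, breakdown of a classical solution forces $\int_0^{T^*}\|\nabla u\|_{L^\infty}dt=\infty$. Huang, Li and Xin [11] removed the restriction on the viscosities. Sun, Wang and Zhang [22] proved that the density must become unbounded when $\lambda<7\mu$. These criteria do not say which data blow up.

The blow-up theorems of Xin [23] and Xin and Yan [24] concern gas surrounded by vacuum. Merle, Raphaël, Rodnianski and Szeftel [19] constructed implosions for (1.1) in $\mathbb R^3$, for almost every $1<\gamma<1+2/\sqrt3$. Their construction was extended in [2, 3, 20], and to heat-conducting gases in [8]. In these works the data are selected near a self-similar Euler profile, subject to finitely many constraints, and numerical evidence suggests that the profiles are unstable [1]. Stable implosions are known for the non-isentropic Euler equations [4].

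It is therefore natural to ask whether singularities of (1.1) are exceptional. For the isothermal gas with a central vacuum, we show that they are the rule.

**Theorem 1.1.** *Let $\gamma=1$. Let $(\rho_0,u_0)$ be spherically symmetric, satisfy (1.2), and obey*

$$
|\nabla\rho_0|^2+|\Delta u_0|\le C_0\rho_0\quad\text{in }\Omega \tag{1.5}
$$

*for some $C_0$. Suppose that the largest ball centred at the origin on which $\rho_0$ vanishes has radius $r_*\in(0,R)$. Then there is $\nu_0>0$ such that, whenever $\nu\le\nu_0$,*

$$
T^*\le r_*\,(A|\log\nu|)^{-1/2}.
$$

*The radius $r_0(t)$ of the vacuum ball tends to zero as $t\to T^*$. For some $c>0$ and all $t$ near $T^*$,*

$$
-\dot r_0\ge c|\log r_0|^{1/2},\qquad \sup_{|x|\le 2r_0}\rho\ge \frac{c|\log r_0|^{1/2}}{r_0}. \tag{1.6}
$$

Condition (1.5) makes the data compatible for every $\nu$. It holds, for instance, when $u_0=0$ and $\rho_0$ is the restriction of a nonnegative $C^2$ function on $\mathbb R^3$.

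For fixed viscosity we have the following result. Given $r_*\in(0,R)$, let $\mathcal A$ be the set of spherically symmetric pairs $(\rho_0,g)\in H^3\times H_0^1$ with $\rho_0\ge0$ and $\rho_0=0$ in $B_{r_*}$. Each pair determines $u_0\in H^1_0\cap H^3$ through the compatibility condition of [6],

$$
-\mathcal Lu_0+\nabla P(\rho_0)=\rho_0g .
$$

**Theorem 1.2.** *Let $\gamma=1$, and fix any admissible $\mu,\lambda$. There is a nonempty open subset of $\mathcal A$, containing $C^\infty$ data, on which $T^*<\infty$, $r_0(t)\to0$, and (1.6) holds. In particular, the classical solutions with these data break down in finite time.*

**Remark 1.1.** In Theorem 1.1 the gas may initially move away from the centre. The pressure alone produces the singularity. Both theorems follow from an explicit condition on the data, Proposition 2.1, and no self-similar profile or spectral analysis is used.

We do not treat $\gamma>1$, strictly positive densities, or non-symmetric perturbations. For $\gamma>1$, the equation (2.4) below acquires the term $(\gamma-1)P(\Sigma-P)$, which has the wrong sign where the gas expands.

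**Remark 1.2.** Cavity collapse goes back to Rayleigh. It was studied by Hunter [14] for compressible inviscid fluids and by Zababakhin [25] for viscous incompressible ones. For viscosities that degenerate at vacuum, the finite-time vanishing of vacuum in one dimension is due to Li, Li and Xin [15].

Our main unknown $\Sigma$ is the negative of the effective viscous flux of Hoff [10] and Lions [17]. Its parabolic equation is a familiar tool in one dimension. Formula (2.10) is a spherical version of the representation of Kazhikhov and Shelukhin [16]. Lemma 2.5 is a virial argument in the spirit of Sideris [21].

The main new step is the minimum principle of Proposition 3.1, which limits the deceleration of the vacuum boundary. It is combined with Lemma 3.3, in which the convergence of the gas accelerates that boundary. The source of this acceleration is the term $\rho(4a-\Sigma)$ in (2.5). At the vacuum boundary in dimension $d$, its analogue equals $(d-2)\rho a$. No upper bound on the solution is needed in these steps.

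**Remark 1.3.** Section 2 contains lower bounds for $\Sigma$ in the whole ball and shows that the vacuum boundary starts to move quickly. Section 3 improves these bounds near the vacuum and proves the collapse.

## 2. Lower bounds of the effective pressure

By uniqueness the solution is spherically symmetric, so $\mathcal Lu=\nu\nabla\operatorname{div}u$. We replace

$$
(x,t,u,\rho)\quad\text{by}\quad\Big(\frac x{r_*},\ \frac{\sqrt A\,t}{r_*},\ \frac u{\sqrt A},\ \frac{\sqrt A\,r_*}{\nu}\rho\Big). \tag{2.1}
$$

This reduces the problem to $A=\nu=r_*=1$. We still write $R$ for the radius of the domain, and intervals in $r$ are always intersected with $[0,R]$.

From now on $u$ is the radial component of the velocity, $\dot f=f_t+uf_r$, and $f_\pm=\max(\pm f,0)$. Set

$$
\begin{gathered}
\Sigma=\rho-\operatorname{div}u,\quad a=-\frac ur,\quad b=-\frac{\dot u}r,\quad q=\Sigma-3a=\rho+ra_r,\quad Z=r^3q,\\
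m=\int_0^r\rho s^2ds,\qquad \xi=\int_0^r\rho\,ds,\qquad I=\int_0^r\rho\,a\,s\,ds .
\end{gathered}\tag{2.2}
$$

The definitions and (1.1) give

$$
\begin{gathered}
\dot m=0,\qquad \dot a=a^2+b,\qquad \dot\rho=\rho(\Sigma-\rho),\\
\Sigma_r=\rho rb,\qquad Z_r=\rho r^2(3+r^2b),\qquad r^3a=\int_0^r\Sigma s^2ds-m .
\end{gathered}\tag{2.3}
$$

Using $(f_r)^{\cdot}=(\dot f)_r+(a+ra_r)f_r$, we obtain

$$
\dot Z=r^4b_r+r^3(\rho-q)(a-q),\qquad \dot\Sigma=r^{-2}(r^3b)_r+\Gamma, \tag{2.4}
$$

where

$$
\Gamma=(\rho-q)(a-q)+3a(a+q)=\rho(4a-\Sigma)+6\Big(a-\frac\Sigma3\Big)^2+\frac{\Sigma^2}3 . \tag{2.5}
$$

The vacuum radius $r_0(t)$ is the particle path starting from $r=1$. It is positive for $t<T^*$, because $\nabla u\in L^1(0,t;L^\infty)$. Put $U=-\dot r_0$ and $a_0=U/r_0$. For $r\le r_0$ we have $\Sigma_r=0$, and hence

$$
a=a_0,\qquad \Sigma=3a_0,\qquad Z=0,\qquad b=\dot U/r_0 . \tag{2.6}
$$

At $r=R$ we have $a=b=0$.

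By (1.3) and symmetry, $\rho,a,\Sigma$ are continuous on $\{r\ge r_0(t)\}$ and are $H^1$ in $r$. There we also have $\dot\Sigma\in L^2_tL^2_r$ and $b\in L^2_tH^1_r$. This justifies the chain rules and integrations by parts below.

Finally, the energy identity gives

$$
\frac12\int u^2dm+\int_0^t\!\!\int(\operatorname{div}u)^2r^2drdt\le\mathcal E_0:=\int_0^R\Big(\frac{\rho_0u_0^2}2+\rho_0\log\rho_0-\rho_0+1\Big)r^2dr .
$$

Both theorems are consequences of the following statement.

**Proposition 2.1.** *For every $K\ge1$ there are $\delta>0$ and $N_*$ with the following property. Let $N\ge N_*$, and suppose that at $t=0$*

$$
R\le K,\qquad u\le K,\qquad \Sigma\ge-K,\qquad \|\rho\|_{L^\infty}\le N,\qquad \mathcal E_0\le N, \tag{2.7}
$$

$$
m(1+\delta)\ge N^{1/4},\qquad Z\ge-m\ \text{ on }[1,1+\delta]. \tag{2.8}
$$

*Then $T^*\le(\log N)^{-1/2}$, $r_0(t)\to0$ as $t\to T^*$, and (1.6) holds.*

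We assume (2.7)–(2.8) until the proof of this proposition is complete. Positive constants $c,C$ depend only on $K$. Constants $C_T$ may also depend on the solution on $[0,T]$. We take $\varepsilon$ small depending on $K$, put $\delta=\exp(-\varepsilon^{-3})$, and take $N$ so large that

$$
L_0:=(10\log N)^{1/2}\ge1/\delta .
$$

Define a new time variable $\tau(t)$, with $\tau(0)=0$, by

$$
\dot\tau=\alpha:=\max\{a_0,\ \ell/\varepsilon\},\qquad L=(L_0^2+7\tau)^{1/2},\qquad \ell=L/r_0 . \tag{2.9}
$$

Then

$$
e^\tau r_0\ge1,\qquad \ell\le\varepsilon\alpha,\qquad 0\le\dot L/L\le\varepsilon\alpha .
$$

We also use the weight $w=1+\xi/L$, which is nondecreasing in $r$.

The first lemma shows that the gas shielding the vacuum cannot thin out quickly.

**Lemma 2.2.** *We have $I\ge-L^2w$ and $\dot w\ge-3\varepsilon\alpha w$.*

*Proof.* Label particles by their initial radius $y\ge1$, and let $J=r^2r_y/y^2$. Then $\partial_t\log J=\rho-\Sigma$. Since $I=\int a\,r^{-1}dm$, (2.3) gives

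$$
\dot I=2\int a^2r^{-1}dm+\Sigma-3a_0 .
$$

Integrating in time,

$$
I(y,t)=I(y,0)+\mathcal M(y,t)-\log J(y,t)+\int_0^t\rho(y,t')\,dt'+3\log r_0(t), \tag{2.10}
$$

where $\mathcal M=2\int_0^t\!\int_0^m a^2r^{-1}dm\,dt'\ge0$.

Let $d=r_0^4N^{-4}$. If $1\le y-d\le y'\le y$, or if $y'=1$ and $y\le 1+d$, the energy bound yields

$$
|I(y,t)-I(y',t)|\le r_0^{-2}(2\mathcal E_0NR^2d)^{1/2}\le2 .
$$

If $y\le1+d$, we take $y'=1$, where $I=0$. Otherwise we use $\int Jy^2dy\le R^3/3$ to choose $y'\in[y-d,y]$ with $J(y',t)\le R^3/d$. Moreover,

$$
I(y',0)\ge-K\xi(y',0)\ge-KR^2\xi(y,t)\ge-L\xi(y,t).
$$

In both cases (2.10) gives $I\ge-7\tau-7\log N-2-L\xi\ge-L^2w$.

Next, $\xi=\int r^{-2}dm$, so

$$
\dot\xi=2\int r^{-1}dI=\frac{2I}r+2\int_{r_0}^r\frac{I}{s^2}ds\ge-\frac{2L^2w}{r_0}.
$$

Hence $\dot w\ge-(2\ell+\dot L/L)w\ge-3\varepsilon\alpha w$. ∎

**Lemma 2.3.** *For $r\ge r_0$ we have $a\ge-2Le^\tau w^2$.*

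*Proof.* Let $\mathcal T=\int_0^R\Sigma_-^4w^{-8}r^2dr$. By (2.4), an integration by parts, and Lemma 2.2,

$$
\dot{\mathcal T}\le24\varepsilon\alpha\mathcal T+\int\Big[-12\rho\Sigma_-^2(rb)^2-\frac{32\rho\Sigma_-^3\,rb}{Lw}-4\Sigma_-^3\Gamma+\Sigma_-^4(\rho+\Sigma_-)\Big]w^{-8}r^2dr .
$$

The first two terms in the bracket sum to at most $\rho\Sigma_-^4$, since $L$ is large. By (2.5), the whole bracket is at most

$$
-\tfrac13\Sigma_-^5+\rho\big(16a_-\Sigma_-^3-2\Sigma_-^4\big)\le-\tfrac13\Sigma_-^5+C\rho a_-^4 .
$$

The last identity in (2.3) gives

$$
a_-\le\frac\xi r+\Big(r^{-3}\int_0^r\Sigma_-^4s^2ds\Big)^{1/4}. \tag{2.11}
$$

Put $\bar r=\max(r,r_0)$. Since $\rho\,dr=L\,dw$, Fubini's theorem and Young's inequality give

$$
\begin{aligned}
C\int\rho a_-^4w^{-8}r^2dr&\le \frac{CL^5}{r_0^2}+C\int\frac{Lw}{\bar r}\,\Sigma_-^4w^{-8}r^2dr\\
&\le\frac{CL^5}{r_0^2}+\frac13\int\Sigma_-^5w^{-8}r^2dr+CL^5\int\frac{r^2}{\bar r^5}dr .
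\end{aligned}
$$

The last integral is at most $r_0^{-2}$. Therefore

$$
\dot{\mathcal T}\le24\varepsilon\alpha\mathcal T+CL^5r_0^{-2}\le C\varepsilon\alpha(\mathcal T+L^4e^\tau).
$$

We have $\mathcal T(0)\le K^7\le L_0^4$ and $(L^4e^\tau)^\cdot\ge\alpha L^4e^\tau$. Thus $\mathcal T\le L^4e^\tau$. Inserting this into (2.11) proves the lemma. ∎

This estimate can be turned into a pointwise bound for $\Sigma$.

**Lemma 2.4.** *For $r\ge r_0$ we have $\Sigma\ge-\Theta$, where $\Theta=16Le^\tau w^2$.*

*Proof.* Put $Y=\Sigma+\Theta$ and $B=rb+32e^\tau w$. Then $Y_r=\rho B$ and

$$
\dot Y=r^{-2}(r^2B)_r+f,\qquad f=\Gamma-\frac{32e^\tau\rho}L+\dot\Theta-\frac{64e^\tau w}r .
$$

Where $Y<0$, Lemma 2.3 and (2.5) give $\Gamma\ge\rho\Theta/2\ge32e^\tau\rho/L$. Lemma 2.2 gives $\dot\Theta\ge(1-6\varepsilon)\alpha\Theta\ge64e^\tau w/r$. Hence $f\ge0$ there.

We have $Y>0$ at $t=0$ by (2.7). We have $Y>0$ at $r=r_0$, since there $\Sigma=3a_0\ge-6Le^\tau$. Also $B(R)>0$. Multiplying the equation by $-Y_-r^2$ and integrating gives

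$$
\frac d{dt}\int_{r_0}^RY_-^2r^2dr\le-2\int_{\{Y<0\}}\rho B^2r^2dr+C_T\int_{r_0}^RY_-^2r^2dr .
$$

Gronwall's inequality yields $Y_-=0$. ∎

The next lemma shows that the pressure quickly drives the gas into the vacuum at high speed.

**Lemma 2.5.** *If $U<2L/\varepsilon$ on $[0,t]$, with $t<T^*$, then $\tau(t)<1/2$.*

*Proof.* Suppose not, and put $V=3L_0/\varepsilon$. While $\tau\le1/2$ we have $U\le V$ and $\alpha\le2V$. So this period contains $[0,t_*]$, where $t_*=1/(10V)$. On $[0,t_*]$ we have $r_0\ge1-Vt\ge9/10$.

Let

$$
m_1=N^{1/8},\qquad m_2=\tfrac12N^{1/4},\qquad n=\log(1+m_2/m_1)\ge cL_0^2 .
$$

Let $r_2(t)$ be the smallest radius at which $m=m_2$. The quantity $\eta=\int_0^{2m_2}r^{-1}dm$ satisfies $\eta(0)\ge2m_2(1-\delta)$ by (2.8). By Lemma 2.2, $\dot\eta=I\ge-Vm_2$. Since $\eta\le m_2/r_0+m_2/r_2$, it follows that $1/r_2\ge1-2\delta-3Vt$. Consequently

$$
\int_0^{m_2}\frac{dm}\rho\le\frac{r_2^3-r_0^3}3\le C(\delta+Vt).
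$$

The Cauchy–Schwarz inequality now gives

$$
\int_0^{m_2}\frac{\rho\,dm}{(m+m_1)^2}\ge\frac{cn^2}{\delta+Vt}. \tag{2.12}
$$

Consider

$$
Q=\int_0^{m_2}\Big(\frac1{m+m_1}-\frac1{m_2+m_1}\Big)\frac{dm}r .
$$

It satisfies $0\le Q\le2n$ and $\dot Q=\int_0^{m_2}(m+m_1)^{-2}I\,dm$. We insert (2.10) into $\dot Q$.

Since $\int J\,dm\le N^4$ and $m_2\le m_1^2$, Jensen's inequality gives

$$
\int_0^{m_2}\frac{\log(1+J)}{(m+m_1)^2}dm\le\log(1+N^4)\le Cn .
$$

The terms $I(y,0)\ge-Km$ and $3\log r_0\ge-3$ also contribute at least $-Cn$. With (2.12), we obtain

$$
\dot Q\ge\frac{cn^2}V\log\Big(1+\frac{Vt}\delta\Big)-Cn .
$$

Integrating over $[0,t_*]$ yields

$$
\log\frac1{20\delta}\le \frac{CV^2}n\le C\varepsilon^{-2}.
$$

This contradicts the choice of $\delta$ when $\varepsilon$ is small. ∎

## 3. Improved lower bounds and the collapse of the vacuum

We now work in a thin layer of gas next to the vacuum. Define

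$$
m_*=Le^{-2\tau},\qquad\zeta=\frac m{m_*},\qquad \mathcal D(t)=\{r\ge r_0:\ \zeta<1\},\qquad h=\log\frac r{r_0}.
$$

Since

$$
\dot\zeta\ge(2-\varepsilon)\alpha\zeta, \tag{3.1}
$$

particles may leave $\mathcal D$ but never enter it. By (2.8), $\mathcal D(0)\subset[1,1+\delta]$.

We assume that the following hold on an interval $[0,T]$, with $T<T^*$:

$$
e^\tau r_0\le2;\qquad U\ge-2K,\ \text{ and }U\ge0\text{ when }\tau\ge1;\qquad h\le\sqrt\varepsilon\ \text{ in }\mathcal D. \tag{3.2}
$$

They hold strictly at $t=0$, and we shall improve each of them.

Under (3.2) we have $Lr_0^2/4\le m_*\le Lr_0^2$, $\xi\le\zeta L$ and $a_0\ge-\ell$. Where $\zeta\le1$ we have $w\le2$. Lemmas 2.3 and 2.4 therefore give

$$
\hat a:=a+50\ell>0,\qquad\hat\Sigma:=\Sigma+150\ell>0\qquad\text{where }\zeta\le1 . \tag{3.3}
$$

The following minimum principle interpolates between $Z$, which vanishes at the vacuum boundary, and $\hat\Sigma$, which is positive at the other end of the layer. Let

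$$
\phi(m)=100K\int_0^m(K-m')_+dm' .
$$

This function is concave, with $0\le\phi'\le C$.

**Proposition 3.1.** *Under (3.2), we have in $\mathcal D$*

$$
X:=(1-\zeta)Z+\zeta r_0^3\hat\Sigma+\phi(m)\ge0 ,\qquad
a\ge\underline a:=a_0-\zeta\big(3h\,(a_0)_++2\ell\big).
$$

*Proof.* **Step 1: the equation for $X$.** Put

$$
\begin{gathered}
\omega=(1-\zeta)r^3+\zeta r_0^3,\qquad\vartheta=\frac{\zeta r_0^3}\omega\le\zeta,\qquad\omega'=\frac{r_0^3-r^3}{m_*},\\
H=r_0^3\hat\Sigma-Z=3r_0^3\hat a-(r^3-r_0^3)q,\\
E=3(1-\zeta)+\frac H{m_*}+\phi',\qquad B=\frac{\omega b}r+E .
\end{gathered}
$$

Then $r_0^3\le\omega\le2r_0^3$ and $0\le\phi/\omega\le C\vartheta\ell$. By (2.3),

$$
X=\omega(q+3\vartheta\hat a)+\phi,\qquad X_r=\rho r^2B, \tag{3.4}
$$

$$
\omega_r=\frac{3(1-\vartheta)\omega}r+\rho r^2\omega',\qquad E_r=\rho r^2\Big(\frac{\omega'b}r-\frac6{m_*}+\phi''\Big). \tag{3.5}
$$

By (2.4) and (2.5),

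$$
\dot X=\omega rb_r+3\vartheta\omega b+\omega\big[(\rho-q)(a-q)+3\vartheta a(a+q)\big]+\dot\zeta H+\vartheta\omega(150\dot\ell-3a_0\hat\Sigma).
$$

The first identity in (3.5) shows that

$$
\omega rb_r+3\vartheta\omega b=\frac{\omega^2}{r^2}\Big(\frac{r^4(B-E)}{\omega^2}\Big)_r+\rho r^3\omega'b .
$$

When $E$ is differentiated, the terms containing $\omega'b$ cancel. We arrive at

$$
\dot X=\frac{\omega^2}{r^2}\Big(\frac{r^4B}{\omega^2}\Big)_r+\rho f_1+\omega f_2, \tag{3.6}
$$

where

$$
f_1=\omega(a-q)+r^4\Big(\frac6{m_*}-\phi''+\frac{2\omega'E}\omega\Big),
$$

$$
f_2=q(q-a)+3\vartheta a(a+q)+\frac{\dot\zeta H}\omega+\vartheta(150\dot\ell-3a_0\hat\Sigma)+(2-6\vartheta)\frac{rE}\omega .
$$

We regard $X,f_1,f_2$ as polynomials in $(a,q)$. Their coefficients are bounded for $t\le T$.

**Step 2: $f_1,f_2\ge0$ whenever $X=0$ and $a\ge\underline a$.** At such a pair $(a,q)$ we have $q=-3\vartheta\tilde a$, with $\hat a\le\tilde a\le\hat a+C\ell$. Moreover,

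$$
a\ge0.9(a_0)_+-(a_0)_--2\zeta\ell\ge0.9(a_0)_+-3\ell .
$$

It follows that

$$
\hat a\ge47\ell,\qquad |a|\le\hat a,\qquad 3r_0^3\hat a\le H\le Cr_0^3\hat a,\qquad0\le E\le Cr_0\hat a/L .
$$

For $f_1$, we note that

$$
\frac{2r^4|\omega'|E}\omega\le \frac{C\sqrt\varepsilon\,r_0^3\hat a}{L^2}\le r_0^3a_++\frac{r_0^2}L,
\qquad
\omega(a-q)\ge r_0^3(a_+-2a_-+141\zeta\ell).
$$

Also $6r^4/m_*\ge r_0^2/L$, $a_-\le(a_0)_-+2\zeta\ell$ and $\zeta r_0^3\ell\ge m$. Hence

$$
f_1\ge137m-2r_0^2U_--r_0^4\phi'' .
$$

This is nonnegative if $U\ge0$. If $U<0$, then (3.2) gives $e^{-1}\le r_0\le2$ and $2r_0^2U_-\le4Kr_0^2$. This last quantity is at most $137m$ when $m\ge K$. It is at most $100Kr_0^4=-r_0^4\phi''$ when $m<K$. So $f_1\ge0$.

The first two terms of $f_2$ equal

$$
9\vartheta^2\tilde a(\tilde a-a)+3\vartheta a(\tilde a+a)\ge\vartheta\hat a(6a-C\ell).
$$

By (3.1), the third term is at least $3(2-\varepsilon)\alpha\vartheta\hat a$. For the fourth, we use $\dot\ell\ge a_0\ell\ge-\ell^2$ and $-C\ell\le\hat\Sigma\le3\hat a$. It is at least $-\vartheta\hat a\,(9(a_0)_++C\ell)$. The fifth term is at least $-C\vartheta\hat a\ell$. Altogether,

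$$
f_2\ge\vartheta\hat a\big[(6-3\varepsilon)\alpha-3.6(a_0)_+-C\ell\big]\ge\vartheta\hat a\,\alpha\,(2.4-C\varepsilon)\ge0 .
$$

**Step 3: conclusion.** By (2.2) and (3.4), the actual solution satisfies

$$
r\hat a_r=\frac{X-\phi}\omega-3\vartheta\hat a-\rho .
$$

Fix a point of $\mathcal D$ at which $\zeta=\zeta_1$. Between $r_0$ and this point we have $\vartheta\le\zeta_1$ and $\hat a>0$. Integrating the resulting inequality for $(r^{3\zeta_1}\hat a)_r$ gives

$$
\hat a\ge e^{-3\zeta_1h}(a_0+50\ell)-\frac\xi{r_0}-C\zeta_1h\ell-r_0^{-4}\int_{\mathcal D}X_-dr .
$$

Since $\xi/r_0\le\zeta_1\ell$ and $h\le\sqrt\varepsilon$, this implies

$$
a\ge\underline a-r_0^{-4}\int_{\mathcal D}X_-dr . \tag{3.7}
$$

Thus, where $X<0$, the pair $(a,q)$ lies within $C_T(X_-+\int_{\mathcal D}X_-dr)$ of a pair covered by Step 2. At these points

$$
\rho f_1+\omega f_2\ge-C_T\Big(X_-+\int_{\mathcal D}X_-dr\Big).
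$$

We have $X=0$ at $r=r_0$. By (3.3) and compactness, $X>0$ where $\zeta$ is close to $1$. At $t=0$, (2.7) and (2.8) give $X\ge-m+149m\ge0$.

Multiply (3.6) by $-X_-r^2\omega^{-2}$ and integrate over $\mathcal D$. Using $X_r=\rho r^2B$, we get

$$
\frac d{dt}\int_{\mathcal D}\frac{X_-^2r^2}{\omega^2}dr\le-2\int_{\{X<0\}}\frac{\rho r^6B^2}{\omega^2}dr+C_T\int_{\mathcal D}\frac{X_-^2r^2}{\omega^2}dr .
$$

Hence $X_-=0$, and (3.7) gives $a\ge\underline a$. ∎

It follows that the vacuum boundary can slow down only very gradually, and that the layer stays thin.

**Lemma 3.2.** *Under (3.2),*

$$
\frac{dU}{d\tau}\ge-\frac{13}L\quad\text{a.e.},\qquad\qquad h\le C(\delta+\varepsilon\zeta)\quad\text{in }\mathcal D. \tag{3.8}
$$

*Proof.* We have $X(r_0)=0$, $X\ge0$ and $X_r=\rho r^2B$. Every right neighbourhood of $r_0$ contains mass, and $B$ is continuous in $r$ for almost every $t$. Hence $B(r_0)\ge0$. By (2.6), this says

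$$
r_0\dot U\ge-E(r_0)\ge-C-\frac{12U_+}L .
$$

Dividing by $r_0\alpha=\max(U,L/\varepsilon)$ gives the first estimate.

Along a particle path in $\mathcal D$, Proposition 3.1 and (3.1) give

$$
\dot h=a_0-a\le\alpha\zeta(3h+2\varepsilon)\le\dot\zeta(3h+2\varepsilon).
$$

Since $h\le\delta$ initially, Gronwall's inequality gives the second estimate. ∎

We next show that the boundary in fact speeds up whenever its speed is close to the threshold $L/\varepsilon$.

**Lemma 3.3.** *Assume (3.2). Let $[t',t'']\subset[0,T]$ satisfy $\tau(t'')=\tau(t')+1$, and suppose that $L/\varepsilon\le U\le2L/\varepsilon$ on this interval. Then*

$$
U(t'')-U(t')\ge\frac{8}{\varepsilon L(t')} .
$$

*Proof.* Put $\bar r=r_0(t')$ and $V=L(t')/\varepsilon$. On the interval we have $\alpha=a_0$. The quantities $r_0$, $U$, $a_0$ and $t''-t'$ are comparable to $\bar r$, $V$, $V/\bar r$ and $\bar r/V$ respectively. Set

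$$
\kappa=\varepsilon^{-3},\qquad \bar m=\frac{\kappa\bar r^2}V,\qquad k=\frac{\kappa^2}{\bar rV},\qquad S=\Sigma-3a_0 .
$$

We work in the region $\{r\ge r_0,\ m<\bar m\}$, where $\zeta\le C\kappa/(\varepsilon V^2)$. Since $V\ge1/\delta$, this region lies in $\mathcal D$, and $k\le a_0/10$. By (3.8), its length is at most $C\delta\bar r$. Proposition 3.1 gives $a\ge(1-\zeta)a_0\ge0.9a_0$ and

$$
S=q+3(a-a_0)\ge3(1-\zeta)(a-a_0)-C\zeta a_0\ge-C\zeta a_0\ge-C\varepsilon^2k . \tag{3.9}
$$

Let

$$
\chi(m)=\Big(1-\frac m{\bar m}\Big)_+^2,\qquad\beta(S)=\frac{(k-S)_+^2}{2k},\qquad\mathcal F=\int_{r_0}^R\beta\chi r^2dr .
$$

Then $0\le\mathcal F\le C\delta k\bar r^3$. We have $S(r_0)=0$ and $3\dot a_0=3a_0^2+3\dot U/r_0$. We use (2.4) and (2.6), integrate by parts twice, and discard the nonpositive term containing $\beta''$. This gives

$$
\dot{\mathcal F}\le\Big(r_0^2+\frac3{r_0}\int|\beta'|\chi r^2dr\Big)\dot U+F_1+F_2+F_3, \tag{3.10}
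$$

where

$$
\begin{gathered}
F_1=\int\Big(\beta-\frac k2\Big)r^4\chi''dm,\qquad F_2=4\int\Big(\beta-\frac k2\Big)r^3\chi'dr,\\
F_3=\int\chi\big[\beta'(\Gamma-3a_0^2)+\beta(\rho-\Sigma)\big]r^2dr .
\end{gathered}
$$

Let $\sigma\in[0,1]$ be the fraction of the mass interval $[0,\bar m/2]$ on which $S\ge k/2$. Note that $k\bar r^4/\bar m=\kappa\bar r$.

Where $S\ge k/2$ we have $\beta-k/2\le-3k/8$. Elsewhere (3.9) gives $\beta-k/2\le C\varepsilon^2k$. Hence

$$
F_1\le(-c\sigma+C\varepsilon^2)\kappa\bar r,\qquad|F_2|\le C\delta\kappa\bar r .
$$

The integrand of $F_3$ vanishes unless $|S|\le k$. In that case (2.5) gives

$$
\Gamma-3a_0^2=\rho(4a-\Sigma)+6(a-a_0)^2+S\big(S+2a_0-4(a-a_0)\big)\ge\frac{\rho a_0}2-Cka_0 .
$$

There we also have $\Sigma>0$ and $\beta\le k|\beta'|\le a_0|\beta'|/10$. Moreover $\beta'\le-1/2$ where $S<k/2$. Therefore

$$
F_3\le-\frac{a_0}4\int|\beta'|\chi\,dm+C\delta ka_0\bar r^3\le\big(-c(1-\sigma)+C\delta\kappa\big)\kappa\bar r .
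$$

Thus $F_1+F_2+F_3\le-c\kappa\bar r$, whatever the value of $\sigma$.

The coefficient of $\dot U$ in (3.10) lies in $[0,C\bar r^2]$, and $\dot U+13\alpha/L\ge0$ by (3.8). It follows that

$$
\dot{\mathcal F}\le C\bar r^2\Big(\dot U+\frac{13\alpha}L\Big)-c\kappa\bar r .
$$

Integrating over $[t',t'']$, we find

$$
U(t'')-U(t')\ge\frac{c\kappa-C\delta\kappa^2}V-\frac{13}{L(t')}\ge\frac{c}{\varepsilon^2L(t')} .
$$

This proves the lemma for small $\varepsilon$. ∎

We can now remove the assumption (3.2).

**Proposition 3.4.** *The bounds (3.2) hold on $[0,T^*)$. Moreover, $U\ge L/\varepsilon$ whenever $\tau\ge1/2$.*

*Proof.* Assume (3.2) on $[0,T]$, and put $G=U-2L/\varepsilon$. By (3.8), $dG/d\tau\ge-8/(\varepsilon L_0)\ge-1$.

Let $t_1$ be the first time at which $G\ge0$, if there is one. We claim that $G\ge-1$ on $[t_1,T]$. Suppose that $G(t)<0$ at some $t>t_1$, and let $t'$ be the last zero of $G$ before $t$.

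If $\tau(t)-\tau(t')\ge1$, then $-1\le G\le0$ during the first unit of $\tau$ after $t'$. Lemma 3.3 applies on that interval, so $U$ increases by at least $8/(\varepsilon L(t'))$. Meanwhile $2L/\varepsilon$ increases by at most $7/(\varepsilon L(t'))$. Thus $G$ becomes positive, contrary to the choice of $t'$. Hence $\tau(t)-\tau(t')<1$, and $G(t)\ge-1$.

After $t_1$ we therefore have $U>L/\varepsilon$ and $\alpha=a_0$, so $e^\tau r_0$ is constant. Before $t_1$, Lemma 2.5 gives $\tau\le1/2$. During this initial period,

$$
\log(e^\tau r_0)=\int_0^t(\alpha-a_0)\,dt'\le(1+\varepsilon)\tau<\log2,\qquad U\ge-K-\frac{13}{L_0}>-2K .
$$

Finally, (3.8) gives $h\le C\varepsilon\le\sqrt\varepsilon/2$ in $\mathcal D$.

All the bounds in (3.2) have been strictly improved. Since no particle enters $\mathcal D$, a continuity argument completes the proof. ∎

It remains to exclude a breakdown before the vacuum has disappeared.

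**Lemma 3.5.** *If $T^*<\infty$, then $\inf_{t<T^*}r_0(t)=0$.*

*Proof.* Suppose that $r_0$ is bounded below. In this proof, constants may depend on that bound, on the data and on $T^*$.

The energy inequality bounds $I$ and $\mathcal M$. Hence (2.10) bounds $J$ from below. This bounds $\rho=\rho_0/J$ from above, and (2.10) then bounds $J$ from above as well.

Let $\|\cdot\|$ denote the norm of $L^2(r^2dr)$, and put $D=\int\rho r^4b^2dr$. By (2.3), and since $\Sigma$ is constant for $r\le r_0$,

$$
\|a\|_{L^\infty}\le C(1+\|\Sigma\|),\qquad\|\Sigma\|_{L^\infty}\le C\|\Sigma\|+C\|\Sigma\|^{1/2}D^{1/4}.
$$

Multiplying the second equation in (2.4) by $\Sigma r^2$ and integrating gives

$$
\frac12\frac d{dt}\|\Sigma\|^2+D\le C(1+\|\Sigma\|_{L^\infty})(1+\|\Sigma\|^2)\le\frac D2+C(1+\|\Sigma\|^2)^2 .
$$

The energy inequality gives $\|\Sigma\|^2\in L^1(0,T^*)$. By Gronwall's inequality, $\|\Sigma\|$ is bounded. So are $\|\nabla u\|_{L^2}$ and $\|a\|_{L^\infty}$.

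It follows that $\partial_yI$ and $\partial_y\mathcal M$ are bounded. Differentiating (2.10) in $y$, we get

$$
|\partial_y\log J|\le C+C\int_0^t\big(|\partial_y\rho_0|+|\partial_y\log J|\big)dt' .
$$

Thus $\partial_y\log J$ is bounded in $L^6$. Since $r_y$ is bounded above and below, $\rho$ is bounded in $W^{1,6}$. This contradicts (1.4). ∎

*Proof of Proposition 2.1.* By (2.9) and Proposition 3.4,

$$
\dot\tau\ge\frac{L_0}{\varepsilon r_0}\ge\frac{L_0e^\tau}{2\varepsilon}.
$$

Since $\tau$ is finite for $t<T^*$, this gives $T^*\le2\varepsilon/L_0\le(\log N)^{-1/2}$.

By Lemma 3.5 and $e^\tau r_0\ge1$, we have $\tau\to\infty$. Hence $r_0\le2e^{-\tau}\to0$. Near $T^*$ we have $U\ge L/\varepsilon\ge|\log r_0|^{1/2}$. The layer $\mathcal D\subset[r_0,2r_0]$ carries the mass $m_*\ge Lr_0^2/4$, so the density in it is somewhere at least $cL/r_0$. This proves (1.6). ∎

*Proof of Theorem 1.1.* After the scaling (2.1), the initial velocity is independent of $\nu$. The initial density is $\Lambda\bar\rho$, where $\bar\rho$ is fixed and $\Lambda=\sqrt A\,r_*/\nu$.

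By (1.5), $u_0$ and $\operatorname{div}u_0$ are bounded. So the first three conditions in (2.7) hold with $K$ independent of $\nu$. This fixes $\delta$.

Take $N=\Lambda^2$. We have $\|\rho_0\|_{L^\infty}+\mathcal E_0\le C\Lambda\log\Lambda$. We also have $m(1+\delta)\ge c\Lambda$, because $r=1$ is the edge of the support of $\bar\rho$. Finally, (1.5) gives, at $t=0$,

$$
Z=r^3\rho_0-\int_1^rs^3\,\partial_s(\operatorname{div}u_0)\,ds\ge-\frac{Cm}\Lambda .
$$

Hence (2.7) and (2.8) hold for large $\Lambda$. We apply Proposition 2.1 and undo the scaling. ∎

*Proof of Theorem 1.2.* We work in the variables (2.1). Let $\bar\rho$ be smooth, nondecreasing in $r$, and zero exactly for $r\le1$. Take $\rho_0=\Lambda\bar\rho$ and $g=0$. Then, at $t=0$,

$$
\Sigma=\frac{3m(R)}{R^3}>0,\qquad u=r\Big(\frac m{r^3}-\frac{m(R)}{R^3}\Big)\le0,\qquad\mathcal E_0\le C\Lambda^3 .
$$

Choose $K=2R$ and $N=\Lambda^{7/2}$. For large $\Lambda$, all of (2.7) and the first condition in (2.8) hold strictly.

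These conditions persist under small perturbations in $\mathcal A$. Indeed, $(\rho_0,u_0)$ changes little in $C^1$. The vacuum radius, and hence the scaling (2.1), also changes little.

For the perturbed data, (2.3) gives $Z_r=\rho_0r^2(3+rg)$. A spherically symmetric $g$ that is small in $H^1$ is uniformly small away from the origin. So $Z\ge0$, and Proposition 2.1 applies. ∎
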